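\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rmax}{\rho_*}

\title{Existence of steady viscous compressible flows past an obstacle at arbitrary Mach and Reynolds numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study steady flow of a viscous barotropic gas past a rigid body in three dimensions, with nonzero velocity at infinity. For gases with a maximal density, such as covolume and hard-sphere gases, we prove that a weak solution exists for every Lipschitz body, at every Mach number and every Reynolds number. This is the compressible counterpart of Leray's theorem. For the ideal gas with $\gamma\geq 5/3$, we obtain a solution for every prescribed drag, for every Mach number at small Reynolds number, and for every Reynolds number at small Mach number.

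The construction rests on entropy dissipation and Brouwer degree. Its main feature is that speed and drag are both treated as unknowns, linked by a condition of ``obstacle'' type under which the entropy identity by itself gives properness.
\end{abstract}

\section{Introduction}

Melinand and Zumbrun \cite{MZ} study steady inflow/outflow problems on an interval. In this paper, we take up the problem of a body in a uniform stream. One seeks a steady flow of a viscous gas that adheres to the body and tends to a given constant state at infinity. For an incompressible fluid, Leray \cite{Le} showed in 1933 that such a flow exists at every Reynolds number. For a gas it has, to our knowledge, been constructed only for slow streams.

We have two aims. The first is to prove the analog of Leray's theorem, with no restriction on the data, for gases with a maximal density. The second is to obtain large solutions also for the ideal gas.

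\subsection{Equations and assumptions}

We consider the steady Navier--Stokes equations
\begin{equation}\label{NS}
\dv(\rho u)=0,\qquad \dv(\rho u\otimes u)+\nabla p(\rho)=\dv S(\nabla u)\qquad\text{in }\Omega=\R^3\setminus K,
\end{equation}
with the boundary conditions
\begin{equation}\label{BC}
u=0\ \text{ on }\partial\Omega,\qquad (\rho,u)\to(1,se)\ \text{ as }|x|\to\infty .
\end{equation}
Here $e$ is a fixed unit vector, $s\geq0$ is the speed of the stream, and
\[
S(\nabla u)=\mu\big(\nabla u+\nabla u^T+\lambda\dv u\,\Id\big),\qquad p(\rho)=\kappa\,\Pi(\rho).
\]
The following hypotheses are in force throughout.

\medskip
\noindent(\textbf{H0}) $K$ is the closure of a nonempty bounded open set with Lipschitz boundary, $\Omega$ is connected, $\mu,\kappa>0$, and $\lambda\geq-2/3$.

\medskip
\noindent(\textbf{H1}) For some $1<\rmax\leq\infty$, we have $\Pi\in C[0,\rmax)\cap C^1(0,\rmax)$, $\Pi(0)=0$, $\Pi'>0$, and $\Pi(\rho)\to\infty$ as $\rho\to\rmax$.

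\medskip
\noindent(\textbf{H2}) $\rho\leq C(1+\Pi(\rho))^{3/5}$ on $[0,\rmax)$.

\medskip
\noindent Condition (\textbf{H1}) makes the mechanical energy a strictly convex entropy. When $\rmax<\infty$ we say that the gas has a \emph{maximal density}, and (\textbf{H2}) is then automatic. Examples are the covolume laws $\Pi=(\rho/(1-\rho/\rmax))^\gamma$, $\gamma\geq1$, and the Carnahan--Starling law for hard spheres. The ideal gas $\Pi=\rho^\gamma$ satisfies (\textbf{H2}) when $\gamma\geq5/3$. The Mach number is $s/\sqrt{\kappa\Pi'(1)}$, and the Reynolds number is $s\operatorname{diam}(K)/\mu$.

We extend $u$ by zero on $K$, write $\|\cdot\|_q$ for the $L^q$ norm, and use the convention $(a\otimes b):\nabla\varphi=(a\cdot\nabla\varphi)\cdot b$. Let $Y=L^{6/5}(\Omega)+L^6(\Omega)$. This space is reflexive and contains $L^q(\Omega)$ continuously for $6/5\leq q\leq6$. We set
\[
v=u-se,\qquad N=\|\nabla u\|_2,\qquad P=p(\rho)-p(1),\qquad y=\|\Pi(\rho)-\Pi(1)\|_Y .
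\]
If a vector field $\varphi$ is a constant multiple of $e$ on $K$, we define $\ell(\varphi)$ by $\varphi|_K=-\ell(\varphi)e$. Thus $\ell(v)=s$. We denote by $\mathcal V$ the space of $\varphi\in C_c^\infty(\R^3;\R^3)$ that are a constant multiple of $e$ in a neighborhood of $K$.

\begin{definition}\label{def}
A \emph{weak solution with speed $s\geq 0$ and drag $D$} is a pair $(\rho,u)$ with $0\leq\rho<\rmax$ a.e., $u=0$ on $K$, $v\in L^6(\R^3)$, $\nabla u\in L^2(\R^3)$ and $P\in Y$, such that
\begin{align}
\int_\Omega\rho u\cdot\nabla\psi&=0&&\text{for all }\psi\in C_c^\infty(\R^3),\label{mass}\\
\int_\Omega\big(S(\nabla u)-\rho u\otimes v-P\Id\big):\nabla\varphi&=D\,\ell(\varphi)&&\text{for all }\varphi\in\mathcal V,\label{mom}\\
\int_\Omega S(\nabla u):\nabla u&\leq sD.\label{energy}
\end{align}
\end{definition}

By \eqref{mass}, one may replace $\rho u\otimes v$ by $\rho u\otimes u$ in \eqref{mom}. For $\varphi\in C_c^\infty(\Omega)$, \eqref{mom} is the momentum equation. For $\ell(\varphi)\neq0$, it identifies $D$ as the $e$-component of the force exerted on the body. The conditions $v\in L^6$ and $P\in Y$ express the limits in \eqref{BC}.

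We record some elementary inequalities. Sobolev's inequality and integration by parts give
\begin{equation}\label{sob}
|s|+\|v\|_6\leq CN,\qquad \mu N^2\leq\int_\Omega S(\nabla u):\nabla u .
\end{equation}
By (\textbf{H1})--(\textbf{H2}), for $m$ in a compact subset of $(0,\rmax)$ and all $a\in[0,\rmax)$,
\begin{equation}\label{am}
|a-m|\leq C\min\big\{|\Pi(a)-\Pi(m)|,\ |\Pi(a)-\Pi(m)|^{3/5}\big\}.
\end{equation}
Taking $m=1$ and splitting $\Pi(\rho)-\Pi(1)$ into its $L^{6/5}$ and $L^6$ parts, we obtain
\begin{equation}\label{rho}
\|\rho-1\|_Y\leq Cy,\qquad \|\rho-1\|_{L^2+L^{10}}\leq Cy^{3/5}.
\end{equation}
In particular, the integrals in Definition \ref{def} converge.

\subsection{Main results}

In Section \ref{s:reg}, we solve a regularized problem written in the entropy variable. The argument resembles that of \cite[Section 2.4]{MZ}. Entropy dissipation leaves only the constant solution for constant data, the degree is one, and existence for all data follows once the solution map is proper.

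In Section \ref{s:limit}, we remove the regularization. The outcome is Theorem \ref{alt}: \emph{for any $s_0,D_0>0$ there is a weak solution with $s\leq s_0$ and $D\leq D_0$, with equality in at least one of the two.}

In Section \ref{s:drag}, we decide which equality holds. Our principal result is Theorem \ref{main}: \emph{if the gas has a maximal density, then \eqref{NS}--\eqref{BC} has a weak solution for every $s>0$, $\mu>0$ and $\kappa>0$.} For all laws satisfying (\textbf{H1})--(\textbf{H2}), including the ideal gas with $\gamma\geq5/3$, Theorem \ref{ideal} gives solutions with arbitrary drag, with arbitrary Mach number at small Reynolds number, and with arbitrary Reynolds number at small Mach number.

\subsection{Discussion and open problems}

The earlier existence results known to us for \eqref{NS}--\eqref{BC} with $s>0$ are perturbative. Novotn\'y and Padula \cite{NP} treat three dimensions and Galdi, Novotn\'y and Padula \cite{GNP} treat two, in both cases for small data. We know of no previous construction of a steady Navier--Stokes flow past a body in a supersonic stream.

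The large-data theory of Lions \cite{Li}, developed further in \cite{NS,PW} among others, concerns steady flows driven by a force, with the gas at rest on the boundary and at infinity. The closest work is that of Feireisl and Novotn\'y \cite{FN}, who construct large steady inflow/outflow solutions in \emph{bounded} domains for gases with a maximal density. From them we take the observation that a density bound makes the cutoff argument of Hopf \cite{Ho} available. The time-dependent exterior problem for such gases is studied in \cite{NNR}.

A moving stream in an unbounded domain raises two further difficulties. The total mass is infinite, so it cannot be used to fix the level of the pressure. Moreover, density oscillations could be carried in from upstream, so the usual compactness argument, which integrates an identity over the whole domain, leaves a flux at infinity. We handle the first by a pressure estimate in $Y$. We handle the second by a slowly varying exponential weight, in the spirit of the Goodman-type estimate \cite{Go} used in \cite[Section 2.3]{MZ}.

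Several other ingredients are borrowed. Combining energy estimates with degree goes back to Leray, and the form of the argument used in \cite{MZ} originates in \cite{BMZ}. Prescribing the force in place of the speed is familiar from the steady fall of a body in an incompressible fluid \cite{We,Se}. The use of the entropy variable as unknown follows J\"ungel \cite{Ju}, and the skew-symmetric convection term is due to Temam \cite{Te}. The effective viscous flux and the truncations in Section \ref{s:limit} come from Lions \cite{Li} and Feireisl \cite{Fe}.

We do \emph{not} prove existence for the ideal gas at every prescribed speed when neither the Mach nor the Reynolds number is small; see Remark \ref{gap}. The ideal gas with $\gamma<5/3$ and heat-conducting gases are also left open. So are regularity, absence of vacuum, and the structure of the wake and bow shock.

\section{Existence for a regularized problem}\label{s:reg}

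\subsection{The entropy variable}

Define the enthalpy $h(a)=\int_1^a p'(t)\,dt/t$. By (\textbf{H2}), there are $c,C>0$ such that $h(a)\geq c(1+\Pi(a))^{2/5}-C$ for $a\geq1$. Hence $h$ is an increasing $C^1$ diffeomorphism of $(0,\rmax)$ onto $(h_0,\infty)$, where $-\infty\leq h_0<0$. Let $r$ be its inverse, extended by zero to $w\leq h_0$. Then $r:\R\to[0,\rmax)$ is continuous and nondecreasing, and $r(0)=1$.

We take $w$ as unknown and set $\rho=r(w)$. Then
\begin{equation}\label{growth}
P=\int_0^w r(t)\,dt,\qquad \rho\leq C(1+|w|^{3/2}),\qquad |P|\leq C(|w|+|w|^{5/2}).
\end{equation}
Fix $s_0,D_0>0$ and $0<\eps\leq1$. The regularized problem is a weak form of
\[
\dv(\rho u)=\eps(\Delta w-w),\qquad
\rho u\cdot\nabla v+\tfrac12\dv(\rho u)v+\nabla P+\eps v=\dv S(\nabla u),
\]
with a Neumann condition for $w$. The speed is also unknown, and is tied to the drag by
\begin{equation}\label{pen}
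D=D_0-\eps^{-1}(s-s_0)_+ .
\end{equation}

To be precise, let $H$ be the Hilbert space of pairs $U=(w,v)\in H^1(\Omega)\times H^1(\R^3;\R^3)$ for which $v$ is a constant multiple of $e$ on $K$. For $U\in H$, put $s=\ell(v)$ and $u=v+se$. By \eqref{growth}, $P\in L^2(\Omega)$ and $\rho\in L^4_\loc$, so that $\rho u\in L^2_\loc$. Here and below, ``loc'' refers to bounded subsets of $\Omega$, up to the boundary.

Let $\mathcal T=C_c^\infty(\R^3)|_\Omega\times\mathcal V\subset H$. For $U\in H$ and $\Phi=(\psi,\varphi)\in\mathcal T$, set
\begin{align*}
\mathcal A(U;\Phi)={}&\int_\Omega\Big(\eps\nabla w\cdot\nabla\psi+\eps w\psi-\rho u\cdot\nabla\psi\Big)\\
&+\int_\Omega\Big(S(\nabla v):\nabla\varphi+\eps v\cdot\varphi-P\dv\varphi\Big)\\
&+\frac12\int_\Omega\rho\Big((u\cdot\nabla v)\cdot\varphi-(u\cdot\nabla\varphi)\cdot v\Big).
\end{align*}
We seek $U\in H$ with $\mathcal A(U;\Phi)=D\,\ell(\varphi)$ for all $\Phi\in\mathcal T$, where $D$ is given by \eqref{pen}.

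\subsection{Uniqueness for constant data}

\begin{lemma}\label{entropy}
There is $c_\eps>0$ such that, for all $U\in\mathcal T$,
\[
\mathcal A(U;U)=\mathcal E(U):=\eps\|w\|_{H^1(\Omega)}^2+\eps\|v\|_{L^2(\Omega)}^2+\int_\Omega S(\nabla v):\nabla v\ \geq\ c_\eps\|U\|_H^2 .
\]
\end{lemma}

\begin{proof}
The convection terms cancel when $\varphi=v$. Moreover $\rho\nabla w=\nabla P$, the function $P$ has bounded support, and $u$ vanishes near $K$. Hence $\int_\Omega(\rho u\cdot\nabla w+P\dv v)=\int_\Omega\dv(Pu)=0$. The lower bound follows from \eqref{sob}.
\end{proof}

Choose finite-dimensional spaces $\mathcal T_1\subset\mathcal T_2\subset\dots\subset\mathcal T$ such that each element of $\mathcal T$ is a $C^1$ limit of elements of $\bigcup\mathcal T_n$ supported in a common ball. Define the continuous map $\Psi_n:\mathcal T_n\to\mathcal T_n$ by
\[
\langle\Psi_n(U),\Phi\rangle_H=\mathcal A(U;\Phi)+\eps^{-1}(s-s_0)_+\,\ell(\varphi),\qquad\Phi\in\mathcal T_n .
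\]

\begin{proposition}\label{const}
(i) The map $\Psi_n$ is proper, vanishes only at $U=0$, and has Brouwer degree one.

(ii) The only weak solution with $s=0$ is $(\rho,u)=(1,0)$, and its drag is zero.
\end{proposition}

\begin{proof}
Since $(s-s_0)_+s\geq0$, Lemma \ref{entropy} gives $\langle\Psi_n(U),U\rangle_H\geq c_\eps\|U\|_H^2$. Thus $(1-t)\Psi_n+t\Id$, $0\leq t\leq1$, is a proper homotopy whose only zero is $U=0$. This proves (i).

If $s=0$, then \eqref{energy} and \eqref{sob} give $u=0$. By \eqref{mom}, $P$ is constant. As $P\in Y$, this constant is zero. Hence $\rho=1$ and $D=0$.
\end{proof}

\subsection{Existence for general data}

\begin{proposition}\label{regex}
There are $U=(w,v)\in H$ and $D\in[0,D_0]$ such that
\begin{equation}\label{bounds}
0\leq s\leq s_0+\eps D_0,\qquad D=D_0\ \text{ if }s\leq s_0,\qquad \mathcal E(U)\leq sD,
\end{equation}
and such that, for all $\psi\in H^1(\Omega)$ of bounded support and all $\varphi\in\mathcal V$,
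\begin{align}
\int_\Omega\rho u\cdot\nabla\psi&=\eps\int_\Omega(\nabla w\cdot\nabla\psi+w\psi),\label{emass}\\
\int_\Omega\big(S(\nabla u)-\rho u\otimes v-P\Id+E\big):\nabla\varphi+\int_\Omega f\cdot\varphi&=D\,\ell(\varphi).\label{emom}
\end{align}
Here $\|E\|_{3/2}+\|f\|_{L^1+L^2}\leq C\sqrt\eps$, with $C$ independent of $\eps$.
\end{proposition}

\begin{proof}
By Proposition \ref{const}, $\Psi_n$ is onto. So there is $U_n\in\mathcal T_n$ with $\mathcal A(U_n;\Phi)=D_n\ell(\varphi)$ on $\mathcal T_n$, where $D_n=D_0-\eps^{-1}(s_n-s_0)_+$. Taking $\Phi=U_n$ gives $s_nD_n=\mathcal E(U_n)\geq0$. If $s_n\leq s_0$, then $D_n=D_0$, so $s_n\geq0$. If $s_n>s_0$, then $D_n\geq0$, so $s_n\leq s_0+\eps D_0$. Thus \eqref{bounds} holds for $U_n$, and $U_n$ is bounded in $H$.

A subsequence converges weakly in $H$, almost everywhere, and strongly in $L^q_\loc$ for $q<6$. By \eqref{growth}, $\rho_n$ converges in $L^q_\loc$ for $q<4$, and $P_n$ and $\rho_nu_n$ converge in $L^2_\loc$. We may therefore pass to the limit in each term of $\mathcal A$. This gives $\mathcal A(U;\Phi)=D\ell(\varphi)$ on $\bigcup\mathcal T_n$, and hence on $\mathcal T$. The bounds \eqref{bounds} follow by lower semicontinuity.

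Taking $\varphi=0$ gives \eqref{emass}, by density. Next, the integrand of the convection term in $\mathcal A$ equals
\[
\tfrac12\rho u\cdot\nabla(v\cdot\varphi)-(\rho u\otimes v):\nabla\varphi .
\]
Applying \eqref{emass} with $\psi=v\cdot\varphi$, we obtain \eqref{emom} with
\[
E=\tfrac\eps2\nabla w\otimes v,\qquad f=\eps v+\tfrac\eps2\big(\nabla w\cdot\nabla v+wv\big).
\]
By \eqref{bounds} and \eqref{sob}, the quantities $\sqrt\eps\|w\|_{H^1}$, $\sqrt\eps\|v\|_2$, $\|\nabla v\|_2$ and $\|v\|_6$ are bounded independently of $\eps$. The estimates on $E$ and $f$ follow from H\"older's inequality, using $L^{3/2}\subset L^1+L^2$ for the term $\eps wv$.
\end{proof}

\section{Asymptotic limits: removing the regularization}\label{s:limit}

\subsection{The pressure estimate}

The next lemma applies both to regularized solutions and, with $E=0$ and $f=0$, to weak solutions.

\begin{lemma}\label{pressure}
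Let $v\in L^6$, $\nabla v\in L^2$, $u=0$ on $K$ and $P\in Y$. Suppose that \eqref{emom} holds for all $\varphi\in C_c^\infty(\Omega)$. Then
\begin{equation}\label{pest}
\kappa y\leq C\Big(\mu N+(1+y^{3/5})N^2+\|E\|_{3/2}+\|f\|_{L^1+L^2}\Big),
\end{equation}
where $C$ depends only on $K$, $\lambda$ and $\Pi$.
\end{lemma}

\begin{proof}
By \eqref{sob}, the product $|u||v|\leq |s||v|+|v|^2$ has norm at most $CN^2$ in $L^6+L^3$. The product of a function in $L^2$ or $L^{10}$ with one in $L^6$ or $L^3$ lies in $L^q$ for some $q\in[6/5,6]$. Hence \eqref{rho} gives
\begin{equation}\label{conv}
\|\rho u\otimes v\|_Y\leq C(1+y^{3/5})N^2 .
\end{equation}

The dual of $Y$ is $L^6\cap L^{6/5}$. Let $g\in C_c^\infty(\Omega)$ have norm at most one in this space, and let $\varphi_*=\nabla\Delta^{-1}g$ on $\R^3$. The Calder\'on--Zygmund, Hardy--Littlewood--Sobolev and H\"older inequalities give
\begin{equation}\label{phi}
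\|\nabla\varphi_*\|_{6/5}+\|\nabla\varphi_*\|_6+\|\varphi_*\|_2+\|\varphi_*\|_\infty\leq C .
\end{equation}
Fix an open ball $B\supset K$ and a function $\zeta\in C_c^\infty(B)$ equal to one near $K$. Then $\dv(\zeta\varphi_*)$ belongs to $C_c^\infty(\Omega\cap B)$ and has integral zero.

We use Bogovskii's theorem \cite[Theorem III.3.1]{Ga}: on a bounded Lipschitz domain $O$, every $g_1\in C_c^\infty(O)$ of integral zero is the divergence of some $\varphi_1\in C_c^\infty(O)$ with $\|\varphi_1\|_{W^{1,6}}\leq C(O)\|g_1\|_6$. Apply it with $O=\Omega\cap B$ and $g_1=\dv(\zeta\varphi_*)$, and set $\varphi=(1-\zeta)\varphi_*+\varphi_1$. This field vanishes near $K$, has divergence $g$, and satisfies \eqref{phi}.

At infinity, $\varphi=O(|x|^{-2})$ and $\nabla\varphi=O(|x|^{-3})$. Cutting off at radius $M$ therefore changes $\nabla\varphi$ by $o(1)$ in $L^6\cap L^{6/5}$ as $M\to\infty$. So $\varphi$ may be used in \eqref{emom}, which gives
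\[
\Big|\int_\Omega Pg\Big|\leq C\big(\|S(\nabla u)-\rho u\otimes v+E\|_Y+\|f\|_{L^1+L^2}\big).
\]
Taking the supremum over $g$ and using \eqref{conv}, we obtain \eqref{pest}.
\end{proof}

For the rest of this section, the solutions of Proposition \ref{regex} carry a subscript $\eps$, and constants are independent of $\eps$. We know that $N_\eps\leq C$, and that $y_\eps$ is finite because $P_\eps\in L^2$. Thus \eqref{pest} gives $y_\eps\leq C$. By \eqref{rho},
\begin{equation}\label{L2}
\int_F\rho_\eps^2\leq C(1+|F|)\qquad\text{for every measurable }F\subset\Omega .
\end{equation}
Along a sequence $\eps\to0$, we may assume that $s_\eps\to s$ and $D_\eps\to D$, that $\nabla v_\eps\rightharpoonup\nabla v$ in $L^2$, and that $v_\eps\to v$ weakly in $L^6$ and strongly in $L^q_\loc$ for $q<6$. We put $u=v+se$.

By the fundamental theorem on Young measures \cite{Ba}, we may also assume that there are probability measures $\sigma_x$ on $[0,\rmax)$ such that
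\[
b(\rho_\eps)\rightharpoonup\overline b:=\int b(a)\,d\sigma_x(a)\quad\text{in }L^{6/5}_\loc
\]
for every continuous $b$ with $|b|\leq C(1+\Pi)$. No mass escapes to $\rmax$, since $\Pi(\rho_\eps)$ is bounded in $L^{6/5}_\loc$. Let $\rho=\int a\,d\sigma_x$ and $\overline P=\overline p-p(1)$. Then $\rho-1$ and $\overline P$ belong to $Y$, and lower semicontinuity in \eqref{L2} gives
\begin{equation}\label{L2lim}
\int_F\int a^2\,d\sigma_x\,dx\leq C(1+|F|).
\end{equation}
Since $\rho_\eps\rightharpoonup\rho$ in $L^2_\loc$, we may pass to the limit in \eqref{emass} and \eqref{emom}. We obtain \eqref{mass}, and \eqref{mom} with $\overline P$ in place of $P$. It remains to show that $\sigma_x$ is a Dirac mass.

\subsection{The effective viscous flux}

Set $\nu=\mu(2+\lambda)>0$ and $G_\eps=P_\eps-\nu\dv u_\eps$.

\begin{lemma}\label{flux}
The sequence $G_\eps$ converges to $\overline P-\nu\dv u$ in $L^1$ on compact subsets of $\Omega$.
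\end{lemma}

\begin{proof}
It suffices to prove precompactness. Let $B'\Subset B\Subset\Omega$ be balls, and write $j_\eps=\rho_\eps u_\eps$, which is bounded in $L^{3/2}(B)$. Taking the divergence of the equation expressed by \eqref{emom}, we get
\[
\Delta G_\eps=-\dv\dv(j_\eps\otimes v_\eps)+\dv\dv E_\eps-\dv f_\eps\quad\text{in }B .
\]
Given $\delta>0$, choose a smooth field $\tilde v$ with $\|v-\tilde v\|_{L^{9/2}(B)}\leq\delta$. Then
\[
\limsup_{\eps\to0}\|j_\eps\otimes(v_\eps-\tilde v)\|_{L^{9/8}(B)}\leq C\delta .
\]
On the other hand, $\dv j_\eps=\eps(\Delta w_\eps-w_\eps)$, so that
\[
\dv(j_\eps\otimes\tilde v)=j_\eps\cdot\nabla\tilde v+\eps\dv(\nabla w_\eps\otimes\tilde v)-\eps\nabla w_\eps\cdot\nabla\tilde v-\eps w_\eps\tilde v .
\]
It follows that $\Delta G_\eps=\dv\dv A_\eps+\dv a_\eps$ in $B$, where $\limsup\|A_\eps\|_{L^{9/8}(B)}\leq C\delta$ and, for fixed $\delta$, $a_\eps$ is bounded in $L^1(B)$.

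Extend $A_\eps$ and $a_\eps$ by zero, and write
\[
G_\eps=\Delta^{-1}\dv\dv A_\eps+\Delta^{-1}\dv a_\eps+G'_\eps\quad\text{in }B .
\]
By the Calder\'on--Zygmund inequality, the $L^1(B)$ norm of the first term has upper limit at most $C\delta$. The second term is precompact in $L^1(B)$, being the convolution of $a_\eps$ with a locally integrable kernel. The third is harmonic and bounded in $L^1(B)$, hence precompact in $L^1(B')$. Since $\delta$ is arbitrary, $G_\eps$ is precompact in $L^1(B')$.
\end{proof}

\subsection{Strong convergence of the density}

We measure oscillations by the two nonnegative functions
\[
\Lambda(x)=\int a\log a\,d\sigma_x-\rho\log\rho,\qquad
Q(x)=\int\big(p(a)-p(\rho)\big)(a-\rho)\,d\sigma_x .
\]
Since $p$ is strictly increasing, $Q(x)=0$ only if $\sigma_x$ is a Dirac mass. Moreover, $\Lambda\leq C(1+\int a^{3/2}d\sigma_x)$. By \eqref{L2lim}, the right-hand side has $L^{4/3}(F)$ norm at most $C(1+|F|)^{3/4}$. Since $\|u\|_{L^4(F)}\leq C(1+|F|)^{1/4}$, we get
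\begin{equation}\label{Lu}
\int_F\Lambda|u|\leq C(1+|F|)\qquad\text{for every measurable }F\subset\Omega .
\end{equation}

\begin{lemma}\label{defect}
For every nonnegative $\chi\in C_c^\infty(\R^3)$,
\begin{equation}\label{defeq}
\int_\Omega\chi Q\leq\nu\int_\Omega\Lambda\,u\cdot\nabla\chi .
\end{equation}
\end{lemma}

\begin{proof}
Let $I_k$ be compact intervals containing $1$ and increasing to $(0,\rmax)$. Let $[a]_k$ be the point of $I_k$ nearest to $a$, and define, for $a\geq0$,
\[
b_k(a)=\int_0^a\log[t]_k\,dt,\qquad T_k(a)=ab_k'(a)-b_k(a)=|I_k\cap[0,a]| .
\]
The functions $b_k'(r(w))$ and $T_k(r(w))$ are bounded, Lipschitz, piecewise $C^1$ and nondecreasing in $w$. The first vanishes at $w=0$, and $\rho_\eps\nabla b_k'(\rho_\eps)=\nabla T_k(\rho_\eps)$.

Take $\psi=\chi b_k'(\rho_\eps)$ in \eqref{emass}. Since $\chi u_\eps\in H_0^1(\Omega)$, the left-hand side equals
\[
\int_\Omega\big(b_k(\rho_\eps)u_\eps\cdot\nabla\chi-\chi T_k(\rho_\eps)\dv u_\eps\big).
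\]
By monotonicity, the right-hand side is at least $\eps\int_\Omega b_k'(\rho_\eps)\nabla w_\eps\cdot\nabla\chi$, which tends to zero. Pass to a subsequence along which, for every $k$, $T_k(\rho_\eps)\dv u_\eps$ has a weak limit $W_k$ in $L^2$. Then
\begin{equation}\label{ren1}
\int_\Omega\chi W_k\leq\int_\Omega\overline{b_k}\,u\cdot\nabla\chi .
\end{equation}

We now use the renormalization lemma of DiPerna and Lions \cite{DL,Li}. It states that if $0\leq\rho\in L^2_\loc(\R^3)$, $u\in H^1_\loc(\R^3)$ and $\dv(\rho u)=0$, then
\[
\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0
\]
for every $b\in C^1[0,\infty)$ with $b'$ constant for large arguments. By \eqref{mass} and \eqref{L2lim}, it applies to our limit, extended by zero on $K$. Thus
\begin{equation}\label{ren2}
\int_\Omega\chi T_k(\rho)\dv u=\int_\Omega b_k(\rho)\,u\cdot\nabla\chi .
\end{equation}

By Lemma \ref{flux}, the product $G_\eps T_k(\rho_\eps)$ converges in $\mathcal D'(\Omega)$ to the product of the limits. Therefore, almost everywhere in $\Omega$,
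\[
\nu\big(W_k-\overline{T_k}\dv u\big)=Q_k:=\frac12\iint\big(p(a)-p(a')\big)\big(T_k(a)-T_k(a')\big)\,d\sigma_x(a)\,d\sigma_x(a').
\]
Subtracting \eqref{ren2} from \eqref{ren1}, we find
\[
\frac1\nu\int_\Omega\chi Q_k\leq\int_\Omega\big(\overline{b_k}-b_k(\rho)\big)u\cdot\nabla\chi+\int_\Omega\chi\big(T_k(\rho)-\overline{T_k}\big)\dv u .
\]

Let $k\to\infty$. By monotone convergence, $Q_k$ increases to $Q$. Both $T_k(\rho)$ and $\overline{T_k}$ increase to $\rho\in L^2_\loc$, so the last integral tends to zero. Finally, $b_k(a)\to a\log a-a$ and $|b_k(a)|\leq C(1+a^{3/2})$. By \eqref{L2lim} and dominated convergence, $\overline{b_k}-b_k(\rho)\to\Lambda$ in $L^{4/3}_\loc$. This proves \eqref{defeq}.
\end{proof}

Inequality \eqref{defeq} says that oscillations are damped as they are transported. The next step shows that none can survive the passage from infinity.

\begin{proposition}\label{dirac}
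We have $Q=0$ almost everywhere. Hence $\overline P=p(\rho)-p(1)$.
\end{proposition}

\begin{proof}
Fix a compact interval $J\subset(0,\rmax)$ with $1$ in its interior, and let
\[
Z=\{x\in\Omega:\ \rho(x)\notin J\ \text{ or }\ |v(x)|>1\}.
\]
This set has finite measure, because $\rho-1\in Y$ and $v\in L^6$. By \eqref{Lu}, $\int_Z\Lambda|u|<\infty$.

Outside $Z$ we have $|u|\leq s+1$. There, the inequality $\log t\leq t-1$ and \eqref{am} also give
\[
\Lambda=\int\Big(a\log\frac a\rho-a+\rho\Big)d\sigma_x\leq\frac1\rho\int(a-\rho)^2d\sigma_x\leq CQ .
\]

Let $\chi_L=\exp(-\sqrt{1+|x|^2}/L)$, so that $|\nabla\chi_L|\leq\chi_L/L$. By \eqref{Lu}, the integral of $\Lambda|u|$ over a ball grows polynomially with the radius. Cutting off and using Fatou's lemma, we may thus take $\chi=\chi_L$ in \eqref{defeq}, and the right-hand side is finite. Splitting it over $\Omega\setminus Z$ and $Z$, we obtain
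\[
\int_\Omega\chi_LQ\leq\frac CL\int_\Omega\chi_LQ+\frac CL ,
\]
with $C$ independent of $L$. For large $L$ this gives $\int_\Omega\chi_LQ\leq2C/L$. Since $\chi_L$ increases to $1$ as $L\to\infty$, we conclude that $Q=0$.
\end{proof}

\subsection{Conclusions}

\begin{theorem}\label{alt}
Assume (\textbf{H0})--(\textbf{H2}). For any $s_0,D_0>0$ there is a weak solution of \eqref{NS}--\eqref{BC} whose speed and drag satisfy
\[
0<s\leq s_0,\qquad 0<D\leq D_0,\qquad (s_0-s)(D_0-D)=0 .
\]
\end{theorem}

\begin{proof}
By Proposition \ref{dirac}, the limit $(\rho,u)$ satisfies \eqref{mass} and \eqref{mom}, with $P\in Y$. Inequality \eqref{energy} follows from \eqref{bounds} by lower semicontinuity. Also by \eqref{bounds}, $0\leq s\leq s_0$ and $0\leq D\leq D_0$. If $s<s_0$, then $D_\eps=D_0$ for small $\eps$, and so $D=D_0$.

If $s$ were zero, we would have $D=D_0>0$, contrary to Proposition \ref{const}(ii). Hence $s>0$. Then $N>0$ by \eqref{sob}, and $D>0$ by \eqref{energy}.
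\end{proof}

\section{Flows with prescribed speed or drag}\label{s:drag}

\subsection{The drag estimate}

\begin{lemma}\label{drag}
There are positive constants $C$ and $C_\delta$, $0<\delta\leq1$, depending only on $K$, $\lambda$ and $\Pi$, such that every weak solution satisfies
\begin{equation}\label{drag1}
D\leq C_\delta\,\mu N+C\delta N^2+C_\delta\,y^{3/5}N^2 .
\end{equation}
If $\rmax<\infty$, it also satisfies
\begin{equation}\label{drag2}
D\leq C_\delta\,\mu N+C\delta\rmax N^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use Hopf's cutoff. Let $d=\operatorname{dist}(\cdot,K)$, and let $\tilde d$ be a regularized distance \cite[Ch.~VI]{St}. This is a smooth function on $\Omega$, comparable to $d$, with $|\nabla\tilde d|\leq C$ and $|\nabla^2\tilde d|\leq C/d$. Fix a smooth function $\vartheta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
\[
\varphi_\delta=\operatorname{curl}\Big(\tfrac12\,\vartheta(-\delta\log\tilde d)\;e\times x\Big)\ \text{ in }\Omega,\qquad\varphi_\delta=e\ \text{ on }K .
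\]
This field is smooth and divergence-free, equals $e$ near $K$, and is supported in a ball $B$ independent of $\delta$. Every term of $\nabla\varphi_\delta$ contains a derivative of the cutoff, so $|\nabla\varphi_\delta|\leq C\delta/d^2$. By \eqref{mass} and \eqref{mom},
\[
D=\int_\Omega\big(\rho u\otimes u-S(\nabla u)\big):\nabla\varphi_\delta .
\]
The viscous term is at most $C_\delta\mu N$.

On a bounded Lipschitz domain $O$, Hardy's inequality \cite[Ch.~III]{Ga} states that $\|z/\operatorname{dist}(\cdot,\partial O)\|_2\leq C\|\nabla z\|_2$ for $z\in H^1_0(O)$. Apply it to $u$ times a fixed cutoff equal to one on $B$. With \eqref{sob}, this gives
\[
\int_\Omega|u|^2|\nabla\varphi_\delta|\leq C\delta\int_{\Omega\cap B}\frac{|u|^2}{d^2}\leq C\delta N^2 .
\]
Since $\rho<\rmax$, we obtain \eqref{drag2}. For \eqref{drag1}, write $\rho=1+(\rho-1)$. By \eqref{rho} and \eqref{sob}, the second part contributes at most
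\[
C_\delta\|\rho-1\|_{L^2(\Omega\cap B)}\|u\|_{L^4(B)}^2\leq C_\delta\,y^{3/5}N^2 ,
\]
after enlarging $C_\delta$.
\end{proof}

Given $s_0$ and $\delta$, we shall apply Theorem \ref{alt} with
\begin{equation}\label{D0}
D_0=16\,C_\delta^2\,\mu s_0 .
\end{equation}
By \eqref{energy} and \eqref{sob}, the resulting solution satisfies
\begin{equation}\label{N0}
N^2\leq\frac{s_0D_0}\mu=16\,C_\delta^2s_0^2,\qquad\text{and hence}\qquad C_\delta\,\mu N\leq\frac{D_0}4 .
\end{equation}
If we can show that $D<D_0$, its speed is exactly $s_0$.

\subsection{Gases with a maximal density}

\begin{theorem}\label{main}
Assume (\textbf{H0})--(\textbf{H1}) with $\rmax<\infty$. For every $s_0>0$, $\mu>0$ and $\kappa>0$, problem \eqref{NS}--\eqref{BC} has a weak solution with speed $s_0$. It satisfies $\rho-1\in L^6(\Omega)$ and $u-s_0e\in L^6(\Omega)$. Its drag is positive and is bounded above independently of $\kappa$.
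\end{theorem}

\begin{proof}
Choose $\delta\in(0,1]$ with $C\delta\rmax s_0/\mu\leq1/4$, and take $D_0$ as in \eqref{D0}. This choice does not involve $\kappa$. By \eqref{drag2} and \eqref{N0}, the solution of Theorem \ref{alt} has $D\leq D_0/2$. Hence $s=s_0$. Finally, $\rho-1$ is bounded and belongs to $Y$, so it belongs to $L^6$.
\end{proof}

\subsection{General case}

\begin{theorem}\label{ideal}
Assume (\textbf{H0})--(\textbf{H2}); for instance, let $\Pi=\rho^\gamma$ with $\gamma\geq5/3$.

(i) For all $\mu,\kappa,D_0>0$, there is a weak solution with drag $D_0$ and some speed $s>0$.

(ii) For all $s_0,\mu>0$, there is a weak solution with speed $s_0$ whenever $\kappa$ is sufficiently large.

(iii) For all $s_0,\kappa>0$, there is a weak solution with speed $s_0$ whenever $\mu$ is sufficiently large.
\end{theorem}

\begin{proof}
(i) By \eqref{sob} and \eqref{energy}, every weak solution satisfies $\mu s^2\leq C\mu N^2\leq CsD$. Apply Theorem \ref{alt} with $s_0>CD_0/\mu$. Then $s<s_0$, so $D=D_0$.

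(ii) Choose $\delta\in(0,1]$ with $C\delta s_0/\mu\leq1/4$, and take $D_0$ as in \eqref{D0}. Suppose that the solution of Theorem \ref{alt} has $D=D_0$. Then \eqref{drag1} and \eqref{N0} give
\[
D_0\leq\frac{D_0}2+C_\delta\,y^{3/5}\,\frac{s_0D_0}\mu .
\]
Hence $y\geq y_0$ for some $y_0>0$ independent of $\kappa$. On the other hand, \eqref{pest} and \eqref{N0} give $\kappa y\leq C'(1+y^{3/5})$, with $C'$ independent of $\kappa$. These bounds are incompatible for large $\kappa$. Therefore $D<D_0$ and $s=s_0$.

(iii) Take $\delta=1$ and $D_0$ as in \eqref{D0}. By \eqref{N0}, $N$ is bounded independently of $\mu$. By \eqref{pest}, $y\leq C'(1+\mu)$. Then \eqref{drag1} gives
\[
D\leq\frac{D_0}4+C''(1+\mu)^{3/5},
\]
with $C'$ and $C''$ independent of $\mu$. Since $D_0$ is proportional to $\mu$, we have $D<D_0$ for large $\mu$. Hence $s=s_0$.
\end{proof}

\begin{remark}\label{gap}
For the ideal gas, the last term in \eqref{drag1} may grow faster than $N^2$, and we have not been able to absorb it for general data. Theorem \ref{alt} does identify the only possible obstruction. If some speed $s_0$ were not attained, there would be flows of speed less than $s_0$ with arbitrarily large drag. Any bound on the drag in terms of the speed would therefore extend Theorem \ref{main} to the ideal gas with $\gamma\geq5/3$.
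\end{remark}

\end{document}
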